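\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[A non-abelian Weyl group multiple Dirichlet series]{A non-abelian Weyl group multiple Dirichlet series and the first moment of cubic zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\newcommand{\fld}{\mathrm{fld}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
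For a cubic \'etale algebra $K$ over $\Q$, let $L(s,K)=\zeta_K(s)/\zeta(s)$. From these $L$-functions we build a double Dirichlet series that continues meromorphically to $\C^2$ and has a group of functional equations of type $B_2$. Its coefficients come from the two-dimensional representation of $S_3$ instead of from power residue symbols, and its $p$-part is an explicit vector of five rational functions. We use it to evaluate, unconditionally, the smoothed first moment of $L(\frac12,K)$ over cubic fields of discriminant about $X$. There are main terms of orders $X\log X$, $X^{5/6}\log X$ and $X^{3/4}\log X$, each with an explicit positive coefficient, and the error is $O(X^{3/4-\delta})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\chi_d$ be the quadratic character of discriminant $d$. Once its terms are multiplied by suitable correction factors, the sum $\sum_d L(s,\chi_d)|d|^{-w}$ continues to all of $\C^2$ and acquires a finite reflection group of symmetries. This is the first example of a \emph{Weyl group multiple Dirichlet series}, and Goldfeld and Hoffstein \cite{GH} used it to study the mean value of $L(\frac12,\chi_d)$. Such series now exist for every root system \cite{wmd1,CG1,CG2}. The main step in constructing one is to find its \emph{$p$-part}, a rational function obeying local versions of all the functional equations. Chinta, Friedberg and Gunnells \cite{CFG} determined the structure of the $p$-parts in the quadratic case. More recently, Sawin and Whitehead \cite{SW} classified the members of a much wider class of series over function fields that have finitely many functional equations.

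All these series are made from power residue symbols, so the families of $L$-functions they control are families of abelian twists. In this paper we construct one for a non-abelian family. Let $K$ run over the isomorphism classes of cubic \'etale $\Q$-algebras, let $D_K$ be the discriminant, and put $L(s,K)=\zeta_K(s)/\zeta(s)$. For a non-Galois cubic field this is the Artin $L$-function of the two-dimensional representation of $S_3$. Given a function $\psi$ of $K\otimes\Q_3$, we define
\begin{equation}\label{eq:Z}
Z^\pm(s,w;\psi)=\sum_{\pm D_K>0}\frac{\psi(K)\,L(s,K)}{|\Aut K|\,|D_K|^{w}}\prod_{p\ne3}G_p(K).
\end{equation}
Here $G_p(K)$ is a rational function of $p^{-s}$ and $p^{-2w}$, given in \eqref{eq:G}, that depends only on the splitting type of $p$ in $K$. Put
\[
\cP=s^2(s-1)^2(s+2w-2)^2(w-1)(w-\tfrac56)(s+w-\tfrac32)(s+w-\tfrac43).
\]

\begin{theorem}\label{thm:A}
The functions $\cP Z^\pm(s,w;\psi)$ extend holomorphically to $\C^2$. The collection of series \eqref{eq:Z} satisfies functional equations under
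\[
\sigma_1(s,w)=(1-s,\ s+w-\tfrac12),\qquad \sigma_2(s,w)=(s+2w-1,\ 1-w),
\]
which generate the Weyl group of type $B_2$.
\end{theorem}

The functional equations are \eqref{eq:fe1} and \eqref{eq:fe2} below. Our application is to the first moment of the central values.

\begin{theorem}\label{thm:B}
There are constants $\delta>0$, $A_\theta^\pm$ and $B_\theta^\pm$ such that for every $W\in C_c^\infty(0,\infty)$,
\begin{multline*}
\sum_{\substack{K\text{ cubic field}\\ \pm D_K>0}}L(\tfrac12,K)\,W\Big(\frac{|D_K|}X\Big)\\
=\sum_{\theta\in\{1,\frac56,\frac34\}}\int_0^\infty W\Big(\frac tX\Big)\,t^{\theta-1}\big(A^\pm_\theta\log t+B^\pm_\theta\big)\,dt+O_W(X^{3/4-\delta}).
\end{multline*}
The $A_\theta^\pm$ are positive. They are given by \eqref{eq:const} and by $A_\theta^-/A_\theta^+=3,\sqrt3,\sqrt2$ for $\theta=1,\frac56,\frac34$.
\end{theorem}

The closest earlier work is that of Shankar, S\"odergren and Templier \cite{SST}, who pose the first moment as an open problem. For fields inert at a given prime they prove the upper bound $O(X^{29/28})$, and they obtain the terms with $\theta=1$ assuming either the Lindel\"of hypothesis or the nonnegativity of the central values. The terms with $\theta=\frac56$ reflect the secondary term in the count of cubic fields \cite{BST,TT2}; compare \cite{CFLS}. The terms with $\theta=\frac34$ have no counterpart in that count. They come from the image of the polar line $s=1$ under $\sigma_2$. In this they resemble the term $X^{3/4}$ in the third moment of quadratic $L$-functions, which was predicted in \cite{DGH} and established by Diaconu and Whitehead \cite{DiW}.

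The proofs have three ingredients.
\begin{itemize}
\item We compose Shintani's functional equation for binary cubic forms \cite{Shin,DW} with the reflection principle behind the Ohno--Nakagawa identity \cite{Ohno,Nak}, in the cohomological form due to O'Dorney \cite{OD}. At each $p\ne3$ the composite acts diagonally on five simple functions (Proposition~\ref{prop:fe}). This takes the place of the decomposition into even and odd parts in \cite{CG1,CFG}.
\item We exhibit a $p$-part compatible with this operator and with the functional equation of $L(s,K)$ (Theorem~\ref{thm:ppart}).
\item We remove the correction factors by a sieve, as in \cite{DiW}. This needs a sharp bound for the second moment (Proposition~\ref{prop:second}), which we get by a recursion of the kind used by Heath-Brown \cite{HB} and Li \cite{Li}.
\end{itemize}
The type $B_2$ was suggested by the classification of rank two Nichols algebras over non-abelian groups \cite{HV}, together with the links between Nichols algebras and arithmetic in \cite{ETW,SW}. None of that theory is used below. The appearance of $L(s,K)$ in counts of cubic fields, which our reflection also expresses, was found by Cohen and Thorne \cite{CT}. A different double Dirichlet series attached to binary cubic forms is studied in \cite{LT}.

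Section~2 contains the local computations, and Section~3 the functional equation in $w$. We give the $p$-part in Section~4 and prove Theorem~\ref{thm:A} in Section~5. Section~6 collects mean value estimates, Section~7 carries out the sieve, and Section~8 computes the main terms. Implied constants may depend on the small number $\eps>0$, and so may exponents written $O(1)$.

\section{Local weights}

A \emph{weight} at $p$ is a function on the finite set of isomorphism classes of cubic \'etale $\Q_p$-algebras. It is a \emph{splitting weight} if it depends only on the splitting type $(111)$, $(12)$, $(3)$, $(1^21)$ or $(1^3)$. Let $\lambda$ take the values $2,0,-1,1,0$ on these types, and let $\chi$ take the values $1,-1,1,0,0$. We write
\[
f=[a,b,c,m_1,m_2]
\]
for the splitting weight that equals $a+b\chi+c\lambda$ on the three unramified types and has $f(1^21)=m_1$ and $f(1^3)=m_2$. On the unramified types, $\chi^2=1$, $\chi\lambda=\lambda$ and $\lambda^2=1+\chi+\lambda$. With $x=p^{-s}$ and $\Pi(x)=(1-x^2)(1-x^3)$, the Euler factor of $L(s,K)$ is the weight
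\begin{equation}\label{eq:Lp}
L_p(x)=\frac1{1-\lambda x+\chi x^2}=\frac{[1,\ x^3,\ x+x^2,\ (1+x)(1-x^3),\ \Pi(x)]}{\Pi(x)}.
\end{equation}

Let $V$ be the space of binary cubic forms $v=v_0X^3+v_1X^2Y+v_2XY^2+v_3Y^3$, with $\GL_2$ acting by $(gv)(X,Y)=v((X,Y)g)/\det g$. By the Delone--Faddeev correspondence, orbits over $\Z$, $\Z_p$ or a field correspond to cubic rings. For a cubic \'etale $\Q_p$-algebra $A$, let $v_A$ be a form attached to its maximal order. A $\GL_2(\Z_p)$-invariant Schwartz function $\Phi$ on $V(\Q_p)$ defines the weight
\[
e_\Phi(A)=\sum_{g\in\GL_2(\Z_p)\backslash\GL_2(\Q_p)}\Phi(gv_A)\,|\det g|_p^{2w}.
\]
The sum converges for $\Re w>\frac16$ and is a rational function of $u=p^{-2w}$ \cite{DW}. If $\Phi$ is supported on $V(\Z_p)$, it is the sum of $\Phi(R)[\mathcal O_A:R]^{-2w}$ over the orders $R$ of $A$.

There are six orbits on $V(\F_p)$: the five splitting types and $0$. We use the following invariant functions, counting every point of $\mathbb P^1(\F_p)$ as a triple zero of the form $0$. Let $\phi_0=1$. Let $\phi_1+1$ be the number of zeros in $\mathbb P^1(\F_p)$, let $\phi_2$ be the number of multiple zeros, and let $\phi_3$ be the indicator function of the forms with a triple zero. Put $\chi(0)=0$, and let $\delta_0$ be the indicator function of $0$. We lift these functions to $V(\Z_p)$ and write $e_j=e_{\phi_j}$.

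\begin{lemma}\label{lem:table}
Let $\Delta(u)=(1-u)(1-pu^3)$. For every $p$ we have $e_\chi=[0,1,0,0,0]$ and
\begin{align*}
\Delta(u)e_0&=[1+u^2,\ 0,\ u,\ 1+u,\ 1],\\
\Delta(u)e_1&=[u+pu^2,\ 0,\ 1,\ 1+pu^2,\ pu^2],\\
\Delta(u)e_2&=[u(1+u)(1+pu),\ 0,\ u(1+pu^2),\ (1+u)(1+pu^2),\ 1+pu^2],\\
\Delta(u)e_3&=[u^2+pu^3,\ 0,\ pu^4,\ u+pu^3,\ 1].
\end{align*}
Consequently $[a,b,c,m_1,m_2]=be_\chi+\sum_j\alpha_je_j$, where
\begin{equation}\label{eq:alpha}
\begin{aligned}
\alpha_0&=(1+pu^2)a-u(1+pu)m_1,&\quad \alpha_1&=c-um_1+u^2m_2,\\
\alpha_2&=(1+u)m_1-a-c-um_2,& \alpha_3&=c-m_1+m_2.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The first row is the formula $e_0(A)=\zeta_p(4w)\zeta_p(6w-1)\zeta_A(2w)/\zeta_A(4w)$ of \cite{DW}. Only unramified maximal orders have $\chi\neq0$, which gives $e_\chi$. Scaling gives $e_{\delta_0}=u^2e_0$. Since $\phi_2=1-\chi^2+p\delta_0$, we get $e_2=(1+pu^2)e_0-[1,0,0,0,0]$.

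A non-maximal order whose form has no triple zero modulo $p$ is the product of $\Z_p$ and a non-maximal quadratic order, and $\phi_1=1$ on it. These orders contribute $ku/(1-u)$, where $k$ is the number of factors $\Q_p$ of $A$. Also $\phi_1$ vanishes on nonzero forms with a triple zero. Hence
\[
e_1=pu^2e_0+\frac{[u,0,1,1,0]}{1-u},\qquad e_3=e_0-\frac{[1,0,u,1,0]}{1-u}.
\]
This proves the table. One checks \eqref{eq:alpha} on each row.
\end{proof}

Fourier transforms on $V$ are taken with respect to the pairing
\[
v_3v_0'-\tfrac13v_2v_1'+\tfrac13v_1v_2'-v_0v_3'
\]
and the measures that give $V(\Z_p)$ and $V(\F_p)$ volume $1$. The next lemma is contained in \cite{Mori,TT1}. We give a proof that we can adapt to $p=3$ later.

\begin{lemma}\label{lem:FT}
For $p\ne3$, on $V(\F_p)$,
\[
\hat\phi_0=\delta_0,\quad \hat\phi_1=p^{-1}\phi_3,\quad \hat\phi_2=p^{-2}\phi_2,\quad \hat\phi_3=p^{-3}\phi_1,\quad \hat\chi=\chi_{-3}(p)p^{-2}\chi.
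\]
\end{lemma}

\begin{proof}
The forms vanishing to order at least $j$ at a given point make up a subspace of codimension $j$. Its annihilator is the corresponding subspace for $4-j$. Summing the indicator functions over all points gives $\phi_1+1$, $\phi_2$ and $\phi_3+p\delta_0$ for $j=1,2,3$, and the first four formulas follow.

The unramified orbits have sizes in the ratio $1:3:2$. So $\chi$ spans the orthogonal complement of $\phi_0,\dots,\phi_3,\delta_0$ among invariant functions, and $\hat\chi$ is a multiple of $\chi$. The subspaces $v_1=v_2=0$ and $v_0=v_3=0$ annihilate each other, and the sums of $\chi$ over them are $\chi_{-3}(p)(p-1)^2$ and $(p-1)^2$. This determines the multiple.
\end{proof}

\section{The functional equation in $w$}

For a system of weights $f=(f_p)$, put
\[
\xi^\pm(w;f)=\sum_{\pm D_K>0}\frac{\prod_pf_p(K\otimes\Q_p)}{|\Aut K|\,|D_K|^w},
\]
and let $\xi$ be the column vector with entries $\xi^+,\xi^-$. Suppose that $f_p=e_{\Phi_p}$, where $\Phi_p$ is supported on $V(\Z_p)$ and equals $\phi_0$ for almost all $p$. Then $\xi^\pm$ is a Shintani zeta function with congruence conditions. By \cite{Shin,DW} (see also \cite{TT1}), $(w-1)(w-\frac56)\xi^\pm$ is entire and polynomially bounded in vertical strips, and
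\begin{equation}\label{eq:shin}
\xi(w;e_\Phi)=3^{3-3w}c(w)\begin{pmatrix}-\sin2\pi w&\sin\pi w\\3\sin\pi w&-\sin2\pi w\end{pmatrix}\xi(1-w;e_{\hat\Phi}),
\end{equation}
where
\[
c(w)=\frac{3^{1-3w}}{2\pi^{4-4w}}\,\Gamma(1-w)^2\,\Gamma(\tfrac56-w)\,\Gamma(\tfrac76-w).
\]
The weights on the right of \eqref{eq:shin} are evaluated at $1-w$.

The Fourier transform exchanges $\phi_1$, which carries the coefficients of $L(s,K)$, with $\phi_3$, which detects total ramification. We undo this exchange by a second duality. For $d\in\Q^\times/\Q^{\times2}$, let $M_d$ be $\Z/3\Z$ twisted by the character of $\Q(\sqrt d)$. Its Cartier dual is $M_{-3d}$. Over $\Q$ or a completion, $H^1(M_d)/\{\pm1\}$ classifies the cubic \'etale algebras with discriminant in the class $d$, and
\[
\sum_{D_K\in d}\frac{h(K)}{|\Aut K|}=\frac1{2|H^0(\Q,M_d)|}\sum_{\beta\in H^1(\Q,M_d)}h(\beta).
\]
For a function $h_v$ on $H^1(\Q_v,M_d)$, use the Tate pairing to define
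\[
\check h_v(\beta')=\frac1{|H^0(\Q_v,M_d)|}\sum_\beta h_v(\beta)\langle\beta,\beta'\rangle,\qquad \beta'\in H^1(\Q_v,M_{-3d}).
\]
If almost every $h_v$ is the indicator function of the unramified classes, then
\begin{equation}\label{eq:poisson}
\frac1{|H^0(\Q,M_d)|}\sum_{\beta}\prod_vh_v(\beta)=\frac1{|H^0(\Q,M_{-3d})|}\sum_{\beta'}\prod_v\check h_v(\beta'),
\end{equation}
with sums over global classes. This is Poisson summation together with Poitou--Tate duality, and the constant is fixed by the Greenberg--Wiles formula \cite[Ch.~VIII]{NSW}; see \cite{OD}.

The transform preserves even functions, so it acts on weights. Define $\cR_pf$ by requiring that $A\mapsto|D_A|_p^w\,\cR_pf(A)$ be the transform of $A\mapsto|D_A|_p^wf(A)$. At the real place $H^1=0$, and the transform is division by $3$ if $d>0$ and the identity if $d<0$. Applying \eqref{eq:poisson} to each $d$ and each Dirichlet coefficient gives, for $\Re w>1$,
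\begin{equation}\label{eq:refl}
\xi^+(w;e_{\hat\Phi})=\tfrac13\xi^-(w;\cR e_{\hat\Phi}),\qquad \xi^-(w;e_{\hat\Phi})=\xi^+(w;\cR e_{\hat\Phi}).
\end{equation}

\begin{lemma}\label{lem:R}
For $p\neq3$, $\cR_p[a,b,c,m_1,m_2]=[a,\ \chi_{-3}(p)b,\ um_2,\ m_1,\ c/u]$.
\end{lemma}

\begin{proof}
Here $|H^1(M_d)|=|H^0(M_d)|\,|H^0(M_{-3d})|$. If $\Q_p(\sqrt d)$ is ramified, then $H^1=0$, and the two algebras involved have type $(1^21)$ and discriminants of equal valuation. Otherwise let $1_{\rm ur}$ be the indicator function of the unramified classes. On $H^1(M_d)$ we have $\chi=\chi_d(p)1_{\rm ur}$ and $\lambda=|H^0(M_d)|1_{\{0\}}-1_{\rm ur}$, while $1-1_{\rm ur}$ is the indicator function of the type $(1^3)$. The transform preserves $1_{\rm ur}$ and exchanges $|H^0|1_{\{0\}}$ with $1$. Finally $|D_A|_p^w=u$ for the type $(1^3)$.
\end{proof}

Every splitting weight $f$ equals $e_\Phi$ for the function $\Phi=b\chi+\sum\alpha_j\phi_j$ given by \eqref{eq:alpha}. At $p=3$ we extend the map $f\mapsto\Phi$ linearly to all weights, using combinations of the indicator functions of the orbits $\GL_2(\Z_3)v_A$ on a complementary subspace. Define
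\[
\Gamma_pf=|3|_p^{3w-2}\,(\cR_pe_{\hat\Phi})\big|_{w\mapsto1-w}.
\]
This operator is rational in $p^{-w}$ and holomorphic for $\Re w<\frac56$.

\begin{proposition}\label{prop:fe}
Let $f_p$ be a splitting weight for $p\ne3$, equal to $e_0$ for almost all $p$. Then
\begin{gather*}
\xi(w;f)=M(w)\,\xi(1-w;\Gamma f),\\
M(w)=c(w)\begin{pmatrix}3\sin\pi w&-\sin2\pi w\\-3\sin2\pi w&3\sin\pi w\end{pmatrix}.
\end{gather*}
Put $z=p^{1-2w}$, and let $e_j'$ be $e_j$ evaluated at $1-w$. For $p\ne3$,
\begin{equation}\label{eq:diag}
\Gamma_pe_j=z^je_j'\quad(0\le j\le3),\qquad \Gamma_pe_\chi=z^2e_\chi.
\end{equation}
\end{proposition}

\begin{proof}
The first assertion combines \eqref{eq:shin} and \eqref{eq:refl}. By Lemmas~\ref{lem:table} and~\ref{lem:R}, $\cR_p$ fixes $e_0$ and $e_2$, sends $e_3$ to $ue_1$ and $e_1$ to $e_3/u$, and multiplies $e_\chi$ by $\chi_{-3}(p)$. If $\Phi$ lifts $\phi$, then $\hat\Phi(v)=\hat\phi(pv)$, so $e_{\hat\Phi}=u^{-2}e_{\hat\phi}$. The value of $u$ at $1-w$ is $1/(pz)$. Now apply Lemma~\ref{lem:FT}.
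\end{proof}

\section{The $p$-part}

From now on we also use the coordinates
\[
s_1=s,\qquad s_2=s+2w-1.
\]
In them $\sigma_1$ is $s_1\mapsto1-s_1$, and $\sigma_2$ exchanges $s_1$ and $s_2$. Put $x=p^{-s_1}$ and $y=p^{-s_2}$, so that $u=y/(px)$ and $z=y/x$. The reflection $\sigma_1$ fixes $y$ and exchanges $u$ with $xy$. It therefore fixes
\[
S=u+xy\qquad\text{and}\qquad T=y/p=xu.
\]

Define the splitting weight $N=[N_a,N_b,N_c,N_1,N_2]$ by
\begin{align*}
N_a&=S^2+(y+y^2-Ty)S+1-Ty+Ty^4-T^2y^4,\\
N_b&=Ty^2S^2+(T^2y+T^2y^2-Ty^2)S-T+T^2-T^2y^3+T^3y^4,\\
N_c&=\big(1-T(1+y+y^2+y^3)+T^2y^3\big)S-T(1+y-y^3)+T^2(y-y^3-y^4),\\
N_1&=(1-Ty)\big(1+Ty^3+(1+y+y^2)S\big)-T(1-y^4),\\
N_2&=1+Ty^4+(y+y^2)S.
\end{align*}
The correction factor in \eqref{eq:Z} is
\begin{equation}\label{eq:G}
G_p=G_p(x,y)=\frac{N}{\Pi(y)\,\Delta(u)\,\Delta(xy)}.
\end{equation}
By inspection,
\begin{equation}\label{eq:Gsize}
G_p=1+O\big(|u|+|xy|+|y|/p\big)\qquad\text{if }|u|,|xy|,|y|\le1/p.
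\end{equation}

\begin{theorem}\label{thm:ppart}
The weight $G_p$ is invariant under $\sigma_1$. The $p$-part $F_p(x,y)=L_p(x)G_p(x,y)$ satisfies $\Gamma_pF_p(x,y)=F_p(y,x)$ for $p\ne3$. More precisely,
\begin{equation}\label{eq:F}
F_p(x,y)=\frac{P_0e_0+xP_1e_1+x^2P_2e_2+x^3P_3e_3+x^2P_\chi e_\chi}{\Pi(x)\,\Pi(y)\,\Delta(xy)}
\end{equation}
with the symmetric polynomials
\begin{align*}
P_0&=1+xy(x+y+x^2+xy+y^2)\\
&\qquad+p^{-1}x^2y^2(x^2+xy+y^2+x^2y+xy^2+x^3y^3),\\
P_1&=(1+x)(1+y)(1+x^2y+xy^2),\\
P_2&=-(1+x+x^2)(1+y+y^2)(1+xy),\\
P_3&=(1+x)(1+y)(x+y+x^2y^2),\\
P_\chi&=(x+y)(1+x^2y^2)+xy(1+xy).
\end{align*}
\end{theorem}

\begin{proof}
Invariance under $\sigma_1$ is visible in \eqref{eq:G}. By \eqref{eq:Lp}, the five coordinates of $\Pi(x)L_p(x)N$ are
\begin{gather*}
N_a+x^3N_b+(x+x^2)N_c,\qquad x^3N_a+N_b+(x+x^2)N_c,\\
(x+x^2)(N_a+N_b)+(1+x+x^2+x^3)N_c,\qquad (1+x)(1-x^3)N_1,\qquad \Pi(x)N_2.
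\end{gather*}
Formula \eqref{eq:F} says that these are the coordinates of $\Delta(u)$ times its numerator, which can be read from Lemma~\ref{lem:table}. For instance, the last of the five identities is
\[
\Pi(x)N_2=P_0+pu^2xP_1+(1+pu^2)x^2P_2+x^3P_3.
\]
After substituting $u=y/(px)$, all five are identities of Laurent polynomials in $x,y,p$, and they are verified by multiplying out. (As a check on transcription, at the formal values $p=\frac12$, $x=-2$, $y=3$ both sides are $[-162998,15544,81623,2718,-10233]$.) Since $xz=y$, the formula for $\Gamma_pF_p$ follows from \eqref{eq:F} and \eqref{eq:diag}.
\end{proof}

\section{The global multiple Dirichlet series}

For the sieve we need to vary finitely many correction factors. Let $q$ be squarefree and prime to $3$. A system $g=(g_p)$ is \emph{admissible of level $q$} if $g_3$ is independent of $s$ and $w$, if $g_p=G_p$ for $p\nmid3q$, and if for $p\mid q$
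\[
g_p=\kappa_pG_p+h_p,
\]
with $\kappa_p\in\C$ and $h_p$ a splitting weight with coordinates in $\C[S,y^{\pm1}]$. Put
\[
Z^\pm(s,w;g)=\sum_{\pm D_K>0}\frac{L(s,K)\prod_pg_p(K)}{|\Aut K|\,|D_K|^w},\qquad g_p^*=\frac{\Gamma_p(L_p(x)g_p)}{L_p(y)}.
\]
By Theorem~\ref{thm:ppart}, $g_p^*=G_p(y,x)$ for $p\nmid3q$.

Call a holomorphic function on the tube over an open set $\Omega\subset\R^2$ \emph{moderate} if it is polynomially bounded over each compact subset of $\Omega$. If $\Omega$ is connected, Bochner's theorem \cite[Theorem~2.5.10]{Hor} extends such a function $h$ to the tube over the convex hull. The extension takes no new values, as one sees by extending $1/(h-c)$. We may apply this to $h$ divided by a polynomial, over relatively compact connected subsets of $\Omega$. It follows that the extension is moderate and inherits bounds in auxiliary parameters.

Theorem~\ref{thm:A} is the case $q=1$ of the following result.

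\begin{theorem}\label{thm:global}
For admissible $g$, the functions $\cP Z^\pm(s,w;g)$ are entire and moderate. The implied constants are $q^{O(1)}$ over each compact set, provided $g_3$, the $\kappa_p$, and the degrees and coefficients of the $h_p$ are bounded. Moreover
\begin{align}
Z^\pm(s,w;g)&=\gamma_\pm(s)\,Z^\pm(1-s,s+w-\tfrac12;g),\label{eq:fe1}\\
Z(s,w;g)&=M(w)\,Z(s+2w-1,1-w;g^*),\label{eq:fe2}
\end{align}
where $Z$ is the column vector of $Z^+,Z^-$, and
\[
\gamma_+(s)=\frac{\Gamma_\R(1-s)^2}{\Gamma_\R(s)^2},\qquad \gamma_-(s)=\frac{\Gamma_\C(1-s)}{\Gamma_\C(s)}.
\]
\end{theorem}

\begin{proof}
Fix a large constant $C$, and consider the regions
\[
\Omega_1:\ \Re s_2>|\Re s_1|+C,\qquad \Omega_2:\ \Re s_1>C,\ \Re s_2>C.
\]
In $\Omega_1$ the series for $(s-1)^2Z$ converges absolutely, by \eqref{eq:Gsize} and the convexity bound for $L(s,K)$. There \eqref{eq:fe1} holds term by term, because
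\[
L(s,K)=\gamma_\pm(s)|D_K|^{1/2-s}L(1-s,K)
\]
and every $g_p$ is invariant under $\sigma_1$.

In $\Omega_1\cap\Omega_2$ we have $Z=\xi(w;(L_p(x)g_p))$. Expand each factor with $p\nmid3q$ by \eqref{eq:F}, and the others as in Section~3. This writes $Z$ as an infinite linear combination of Shintani zeta functions. For one of them, let $n$ be the product of the primes $p\nmid3q$ at which the weight is not $e_0$. Let $j_p$ be the index of the weight at $p$, with $j_p=2$ for $e_\chi$. In any vertical strip, this zeta function times $(w-1)(w-\frac56)$ is
\[
\ll q^{O(1)}(1+|w|)^{O(1)}\,n^{10}\prod_{p\mid n}\max(1,|z|)^{j_p}.
\]
This is clear for $\Re w\ge2$. It follows from Proposition~\ref{prop:fe} for $\Re w\le-1$, and from the Phragm\'en--Lindel\"of principle in between. In $\Omega_2$ the coefficient of $e_0$ in \eqref{eq:F} is $1+O(p^{-2})$, and the other coefficients are $O(|x|^{j_p})$. Since $|x|\max(1,|z|)\le p^{-C}$, the expansion converges in all of $\Omega_2$.

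Applying Proposition~\ref{prop:fe} term by term gives \eqref{eq:fe2} in $\Omega_2$. The right side of \eqref{eq:fe2}, multiplied by $(s_2-1)^2$, converges and is moderate in $\sigma_2\Omega_1$, where $\Re w<0$ and $\Re s>1$. So $\cP Z$ is moderate on $\Omega_1\cup\Omega_2\cup\sigma_2\Omega_1$, which contains the half-space $\Omega:\Re(s_1+s_2)>3C$.

The polynomial $\cP$ is invariant under $\sigma_1$, and $\gamma_\pm$ is holomorphic for $\Re s<1$. Hence \eqref{eq:fe1} extends $\cP Z$ to $\Omega\cup\sigma_1\Omega$. The convex hull of this union is the whole space, and Bochner's theorem finishes the proof.
\end{proof}

\section{Mean value estimates}

Write $\xi=\xi_\fld+\xi_\red$, separating the fields from the algebras $\Q\times\Q[X]/(X^2-d)$. We first treat the latter. Here $d$ is $1$ or a fundamental discriminant. We use Heath-Brown's bound \cite[Theorem~2]{HB}
\begin{equation}\label{eq:HB}
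\sum_{1<|d|\le X}|L(s,\chi_d)|^4\ll(X|s|)^{1+\eps}\qquad(\Re s\ge\tfrac12).
\end{equation}

\begin{lemma}\label{lem:red}
Let the weights $f_p$ be uniformly bounded, and splitting weights for $p\ge5$. Suppose that $f_p=1+O(p^{-1-\eps})$ for $p\nmid q$. Then $(w-1)\xi^\pm_\red(w;f)$ is holomorphic for $\Re w>\frac12$, and is $\ll q^{1/4+\eps}|w|^{O(1)}$ for $\Re w\ge\frac12+\eps$. If all the $f_p$ are splitting weights, the residue at $w=1$ is
\begin{equation}\label{eq:resred}
\frac1{4\zeta(2)}\prod_p\frac{pf_p(111)+pf_p(12)+2f_p(1^21)}{2(p+1)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix the square class of $d$ at $\infty$, $2$ and $3$. For $p\ge5$ write $f_p$ as a combination of $1$, $\chi_d(p)$ and $\chi_d(p)^2$, and expand the product. For squarefree $kl$, the sum of $\chi_d(kl^2)|d|^{-w}$ is a combination of the functions $L(w,\psi(\frac\cdot k))/\zeta(2w)$, with $\psi$ a character modulo $24$ and with coefficients $(kl)^{o(1)}$. Write $k=k_1k_2$ with $k_1\mid q$ and $(k_2,q)=1$. By \eqref{eq:HB} and H\"older's inequality, the mean absolute value of these $L$-functions over $k_2\le Y$ is $\ll(k_1|w|)^{1/4+o(1)}Y^{o(1)}$, apart from the pole. So the expansion converges and satisfies the stated bound. The residue comes from the local densities of fundamental discriminants.
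\end{proof}

The convergence in this proof is uniform, so the weights may depend holomorphically on $w$ and on other parameters.

Now let the $f_p$ be splitting weights, almost all equal to $e_0$. It follows that $\xi^\pm_\fld(w;f)$ continues to $\Re w>\frac12$, with at most simple poles at $\theta=1$ and $\theta=\frac56$. The residues are known \cite{DW,BST,TT1,TT2}. They are
\begin{equation}\label{eq:resfld}
c_\theta^\pm\prod_p\ell_p^{\theta}(f_p),
\end{equation}
where
\[
c_1^+=\frac1{12},\quad c_1^-=\frac14,\quad c_{5/6}^+=\frac{2\zeta(1/3)}{3\Gamma(2/3)^3},\quad c_{5/6}^-=\sqrt3\,c_{5/6}^+,
\]
and, for $f=[a,b,c,m_1,m_2]$,
\begin{align*}
\ell_p^{1}(f)&=(1-p^{-1})(a+p^{-1}m_1+p^{-2}m_2),\\
\ell_p^{5/6}(f)&=\frac{1-p^{-2/3}}{1+p^{-1}}\big((1+p^{-2/3})a+p^{-1/3}c+(p^{-1}+p^{-4/3})m_1+p^{-2}m_2\big).
\end{align*}

The next lemma is a weak form of a theorem of \cite{GH}. The characters are ordered slightly differently there, so we include a proof.

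\begin{lemma}\label{lem:GH}
The function $s(s-1)(w-1)(s+w-\frac32)\sum_{\pm d>0}L(s,\chi_d)|d|^{-w}$ is moderate on a convex tube that contains the points with $\Re s\ge\frac12$ and $\Re w\ge\frac34$.
\end{lemma}

\begin{proof}
We suppress the polynomial factor and describe regions by real parts. Let $J_k(s,w)=\sum\chi_d(k)L(s,\chi_d)|d|^{-w}$, where $d$ has a fixed square class at $\infty$ and $2$. By \eqref{eq:HB} it converges for $w>1$, $s+w>\frac32$. By Lemma~\ref{lem:red} it continues to $s>1$, $w>\frac12$, and by the functional equation of $L(s,\chi_d)$ to $s<0$, $s+w>1$. So it is moderate on the convex hull
\[
U:\quad w>\tfrac12,\quad s+w>1,\quad s+2w>2,
\]
with constants $O(\operatorname{rad}(k)^{1/4+\eps})$.

Next expand $L(s,\chi_d)$ in $J_1$, sum over $d$ first, and use quadratic reciprocity. This expresses $J_1$ as a finite sum of series
\[
\sum_dL(w,\chi_d)|d|^{-s}\prod_ph_p(\chi_d(p)),\qquad h_p=1+O(p^{-2s}+p^{-2w}),
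\]
again over fixed square classes. Expanding the product gives a combination of the $J_k(w,s)$ that converges when $(w,s)\in U$ and $s,w>\frac58$. This region contains $(s,w)=(0.7,0.63)$. The convex hull of that point and $U$ contains $(\frac12,\frac34)$ in its interior.
\end{proof}

\begin{proposition}\label{prop:second}
For $\Re s\ge\frac12$, the sum of $|L(s,K)|^2$ over cubic fields with $|D_K|\le X$ is $\ll X^{1+\eps}|s|^{O(1)}$.
\end{proposition}

\begin{proof}
Call $\sigma>1$ \emph{good} if $\sum_K|L(s,K)|^2|D_K|^{-\sigma}\ll|s|^{O(1)}$ for $\Re s\ge\frac12$, the sum being over fields. The convexity bound shows that $2$ is good. We prove that if $\sigma$ is good, then so is every number greater than $2-1/\sigma$. The iterates $2,\frac32,\frac43,\dots$ tend to $1$, so this suffices.

For an order $R$ in a cubic field, maximal at $2$ and $3$, put
\[
B_R=\sum_{(n,6)=1}\frac{\mu^2(n)}{n^{1/2+it}}\,\omega\Big(\frac nY\Big)\prod_{p\mid n}\phi_1(R/pR),
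\]
where $\omega\in C_c^\infty(0,\infty)$ is fixed and real. The quotient of $L(s,K)$ by $\prod_{p\ge5}(1+\lambda p^{-s})$ is majorized, uniformly in $K$, by a Dirichlet series that converges for $\Re s>\frac12$. By the approximate functional equation, a dyadic partition and Mellin inversion, it is therefore enough to prove
\begin{equation}\label{eq:BR}
\sum_R\frac{|B_R|^2}{|\Aut R|}W\Big(\frac{|\disc R|}{X_1}\Big)\ll X_1^{\eps}(1+|t|)^{O(1)}\big(X_1+X_1^{1-\sigma}Y^{4\sigma-2}\big)
\end{equation}
for $X_1\ge Y^2$. Here $W\ge0$ is smooth, compactly supported, and equal to $1$ on $[0,1]$. Indeed, only $Y\ll X^{1/2+\eps}|s|^2$ matters, and we may take $X_1=X^{2-1/\sigma+2\eps}|s|^4$ and discard the non-maximal orders.

Mellin inversion writes the left side of \eqref{eq:BR} as an integral over $s$, $s'$ and $w$ of $Y^{s+s'-1}X_1^w(\xi_\fld^++\xi_\fld^-)(w;f)$ against a rapidly decaying kernel. The only pole of the kernel is a simple one at $w=0$. Here $f_2=f_3=1$, and for $p\ge5$,
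\[
f_p=e_0+(p^{-s}+p^{-s'})e_1+p^{-s-s'}\big((1+z^2)e_0+e_\chi+e_1-e_2\big),
\]
because $\phi_1^2=1+\chi+\phi_1-\phi_2+p^2\delta_0$. Thus
\[
f_p=e_0+(p^{-s}+p^{-s'})e_1+O(|p^{-s-s'}|)\qquad(\Re w\ge\tfrac12).
\]
By \eqref{eq:diag}, when $\Re w\le\frac12$ the weight $\Gamma_pf_p$ has the same shape, with $(s,s',w)$ replaced by $(s+2w-1,s'+2w-1,1-w)$.

Keep $\Re s$ and $\Re s'$ large, and move the $w$-contour to $\frac12+\eps$, crossing $1$ and $\frac56$. Write $\xi_\fld=\xi-\xi_\red$, move the integral of $\xi$ to $\frac12-\eps$, and apply Proposition~\ref{prop:fe}. Leave the reducible part of the dual series on that line. Move its field part to $\Re w=1-\sigma$, crossing $\frac16$ and $0$. The pole at $0$ is simple, since $M(0)=0$. In each of the resulting terms we can now move $\Re s$ and $\Re s'$ to within $O(\eps)$ of the following values:
\[
\begin{array}{c|cccccc}
\Re w&1&\frac56&\frac12\pm\eps&\frac16&0&1-\sigma\\[2pt]\hline
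\Re s&\frac12&\frac23&1&\frac43&\frac32&2\sigma-\frac12
\end{array}
\]
For the four residues this follows from \eqref{eq:resfld}, since $\ell^1_p(e_1)\ll p^{-1}$ and $\ell_p^{5/6}(e_1)\ll p^{-1/3}$. For the two reducible parts it follows from Lemma~\ref{lem:red}. In the last term, $\prod_p\Gamma_pf_p(K)$ is $L(s+2w-1,K)L(s'+2w-1,K)$ times a bounded holomorphic function, and we use that $\sigma$ is good.

Up to the factors allowed in \eqref{eq:BR}, each term is $\ll X_1^{\Re w}Y^{2\Re s-1}$. The first five columns give $O(X_1)$, and the last gives $X_1^{1-\sigma}Y^{4\sigma-2}$.
\end{proof}

Together with \eqref{eq:HB} and Cauchy's inequality, this gives, for the sum over all cubic \'etale algebras,
\begin{equation}\label{eq:first}
\sum_{|D_K|\le X}|L(s,K)|\ll X^{1+\eps}|s|^{O(1)}\qquad(\Re s=\tfrac12).
\end{equation}

\section{Removing the correction factors}

Fix the sign $\pm$ and put
\[
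\cZ(s,w)=\sum_{\pm D_K>0}\frac{L(s,K)}{|\Aut K|\,|D_K|^w}.
\]

\begin{theorem}\label{thm:sieve}
The function $\cP\cZ$ is moderate on the tube over a neighborhood of the half-line $\Re s=\frac12$, $\Re w\ge\frac34$.
\end{theorem}

For squarefree $q$ prime to $3$, let $Z_q$ be the series $Z^\pm(s,w;g)$ of level $q$ with $g_3=1$ and $g_p=G_p-1$ for $p\mid q$. For large $\Re w$ we have $\cZ=\sum_q\mu(q)Z_q$. Using a smooth dyadic partition of unity, write $\cZ=\sum_{Q=2^k}\cZ_Q$, where
\[
\cZ_Q=\sum_q\mu(q)\,\omega(q/Q)\,Z_q.
\]

In this section, points of $\R^2$ denote real parts of $(s_1,s_2)$. The half-line in the theorem starts at $(\frac12,1)$. The \emph{exponent} of a family such as $\cZ_Q$ at a point of $\R^2$ is the infimum of the numbers $E$ such that $\cP\cZ_Q\ll Q^E$ above that point, up to a polynomial factor in $s_1$ and $s_2$. By Theorem~\ref{thm:global} and the three lines theorem, the exponent is a finite convex function on $\R^2$. In particular it is continuous. By \eqref{eq:Gsize} it is negative at $(\frac12,\sigma)$ for large $\sigma$. So it suffices to prove that it is negative at $(\frac12,1)$.

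\subsection*{A deformation}
Fix a point $(s_1^0,s_2^0)$ above $(\frac12,1)$, and mark values there by a subscript $0$. We shall replace $\cZ_Q$ by a family that has the same value at this point and is smaller elsewhere. We have $|y_0|=p^{-1}$, $|S_0|\le2p^{-3/2}$ and $|T_0|=p^{-2}$. Hence at this point
\[
N=1+yS+\lambda S-(\lambda+\chi)T+O(p^{-3}),
\]
and $N_2$ is bounded away from $0$. Let $\kappa_p=1-1/G_p(1^3)_0$, so that $\kappa_p\ll p^{-3/2}$. At our point,
\[
G_p-1-\kappa_pG_p=N/N_2-1=\lambda S_0-(\lambda+\chi)T_0+O(p^{-3}).
\]
Put $\nu=y_0/y$. There is therefore a constant splitting weight $\rho_p\ll p^{-3}$ such that
\begin{equation}\label{eq:def}
g_p=\kappa_pG_p+\nu S_0\,[S,0,1,1,-T]-\nu^2T_0(\lambda+\chi)+\nu^3\rho_p
\end{equation}
equals $G_p-1$ at $(s_1^0,s_2^0)$. Define $\cW_Q$ like $\cZ_Q$, with these $g_p$ for $p\mid q$. Theorem~\ref{thm:global} applies to it. Let $E$ be its exponent, where bounds must now be uniform in the chosen point and may involve a power of
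\[
H=1+|s_1|+|s_2|+|s_1^0|+|s_2^0|.
\]
Theorem~\ref{thm:sieve} will follow once we show that $E(\frac12,1)<0$.

\begin{lemma}\label{lem:vertices}
We have $E\le0$ at $(\frac12,\frac32)$, $(\frac32,\frac12)$ and $(-\frac12,\frac12)$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be small. Above $(\frac12,\frac32+2\eta)$ we have $\Re w=1+\eta$ and $|\nu|=p^{1/2+2\eta}$. Thus
\begin{equation}\label{eq:top}
g_p=\nu S_0\lambda-\nu^2T_0(\lambda+\chi)+O(p^{-3/2+6\eta})\ll p^{-1+4\eta}.
\end{equation}
By \eqref{eq:first}, $E\le4\eta$ there. Letting $\eta\to0$ settles the first point.

Above $(\frac32,\frac12)$ we have $|x|=p^{-3/2}$, $|u|=1$, $|z|=p$ and $|\nu|=p^{-1/2}$. The $e_j'$ are bounded, so \eqref{eq:diag} gives
\[
\Gamma_pf\ll|\alpha_0|+p|\alpha_1|+p^2(|\alpha_2|+|b|)+p^3|\alpha_3|.
\]
By \eqref{eq:alpha} this is $O(p^3)$ for any bounded $f$. For $f=(\lambda+\chi)L_p(x)$ we have $\alpha_3\ll|x|$, so it is $O(p^2)$. Finally,
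\[
[S,0,1,1,-T]\,L_p(x)=[u+x,\ x,\ 1+x+xu,\ 1+x,\ -xu]+O(p^{-2}).
\]
For this weight $b,\alpha_2\ll p^{-3/2}$ and $\alpha_3\ll p^{-2}$, so its transform is $O(p)$. The term $\kappa_pG_p$ contributes $\kappa_pG_p(y,x)\ll p^{-3/2}$ to $g_p^*$. Altogether $g_p^*\ll p^{-1}$.

Moving to $(\frac32+\eps,\frac12)$ changes these bounds by $p^{O(\eps)}$. There the right side of \eqref{eq:fe2} converges absolutely, by \eqref{eq:first}. This settles the second point, and \eqref{eq:fe1} gives the third.
\end{proof}

Convexity now gives $E(\frac12,1)\le0$. Strict inequality requires cancellation in the sum over $q$.

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
For a non-Galois cubic field, $L(s,K)$ belongs to a cuspidal representation of $\GL_2$ that determines $K$, satisfies the Ramanujan conjecture, and has one of two components at infinity. Kowalski and Michel \cite[Theorem~2]{KM} bound the zeros of such a family. For conductors up to $X$, the total number with real part at least $\sigma\ge\frac34$ and height at most $\tau\ge2$ is $\ll\tau^{c}X^{c(1-\sigma)}$, for some constant $c$. The same bound holds for quadratic Dirichlet $L$-functions. We may therefore fix a small $\eta>0$ with the following property. Among all these $L$-functions of conductor at most $Q^5$, only $O(Q^{1/5})$ have a zero of real part at least $1-16\eta$ and height at most $Q^{8\eta}$.

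Write $D_K=dk^2$, with $d$ equal to $1$ or a fundamental discriminant. Call a field $K$ with $|D_K|\le Q^5$ \emph{exceptional} if it is cyclic, or if $L(s,K)L(s,\chi_d)$ has such a zero. By class field theory, there are $\ll|d|^{1/2}|dk^2|^{o(1)}$ cubic fields of discriminant $dk^2$. Hence
\begin{equation}\label{eq:exc}
\sum_{K\text{ exceptional}}|D_K|^{-1/2-\eps}\ll Q^{1/5}.
\end{equation}
Write $\cW_Q=\cW_Q'+\cW_Q''$, where $\cW_Q''$ collects the exceptional fields and all the algebras that are not fields. By \eqref{eq:HB} and Lemma~\ref{lem:red}, $\cP\cW_Q''$ is moderate on the union of the regions
\[
\Re w>1,\ \Re(s+w)>\tfrac32\qquad\text{and}\qquad \Re s>1,\ \Re w>\tfrac12.
\]
So both parts have convex exponents $E'$ and $E''$ on the convex hull of this union. We estimate them at
\[
\mathsf a=(\tfrac12,\tfrac32+2\eta)\qquad\text{and}\qquad\mathsf b=(1+\eps,1+3\eps).
\]

Above $\mathsf b$ we have $\Re w=\frac12+\eps$ and $g_p\ll p^{-3/2+O(\eps)}$. Lemma~\ref{lem:red} and \eqref{eq:exc} give $E''(\mathsf b)\le-\frac14+O(\eps)$. Lemma~\ref{lem:vertices} and convexity give $E(\mathsf b)\le O(\eps)$, so also $E'(\mathsf b)\le O(\eps)$. By \eqref{eq:top}, $E''(\mathsf a)\le4\eta$.

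We claim that $E'(\mathsf a)\le-\eta$. The fields with $|D_K|>Q^5$ contribute $\ll Q^{4\eta-5\eta+\eps}H^{O(1)}$, by \eqref{eq:first} and \eqref{eq:top}. For any other field in $\cW'_Q$, the sum over $q$ is
\begin{equation}\label{eq:qsum}
\frac1{2\pi i}\int_{(1)}\tilde\omega(\tau)\,Q^\tau\prod_{p\ne3}\big(G_p(K)-g_p(K)p^{-\tau}\big)\,d\tau,
\end{equation}
where $\tilde\omega$ is the Mellin transform of $\omega$. We have $\nu S_0=p^{-\beta_1}+p^{-\beta_2}$ and $\nu^2T_0=p^{-\beta_3}$, with $\beta_j$ independent of $p$, $\Re\beta_j\ge1-4\eta$ and $|\Im\beta_j|\le3H$. By \eqref{eq:top}, the product in \eqref{eq:qsum} equals
\[
\frac{L(\tau+\beta_3,K)\,L(\tau+\beta_3,\chi_d)}{L(\tau+\beta_1,K)\,L(\tau+\beta_2,K)}
\]
times a function that is holomorphic and $O(Q^\eps)$ for $\Re\tau\ge-8\eta$. Since $K$ is not exceptional, the Borel--Carath\'eodory and three circles theorems bound these $L$-functions and their reciprocals by $O(Q^\eps)$ at points of real part at least $1-12\eta$ and height at most $\frac12Q^{8\eta}$.

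If $H\le Q^{8\eta}/12$, move the part $|\Im\tau|\le\frac14Q^{8\eta}$ of the contour to $\Re\tau=-8\eta$. This shows that \eqref{eq:qsum} is $\ll Q^{-8\eta+\eps}$. For larger $H$, the trivial bound is $Q^{4\eta+\eps}\ll HQ^{-4\eta+\eps}$. The claim now follows from \eqref{eq:first}.

For small $\eps$, both $E'$ and $E''$ are therefore negative at the midpoint of $\mathsf a$ and $\mathsf b$, and hence so is $E$. This midpoint is close to $(\frac34,\frac54)$. Together with $(\frac32,\frac12)$ and $(-\frac12,\frac12)$ it spans a triangle that contains $(\frac12,1)$ in its interior. Lemma~\ref{lem:vertices} and convexity give $E(\frac12,1)<0$.
\end{proof}

\section{The three main terms}

The pole at $w=\frac34$ is governed by a third local functional. With $r=p^{-1/2}$ and $f=[a,b,c,m_1,m_2]$, put
\begin{multline*}
\ell_p^{3/4}(f)=\big((1+r)^4+r^2\big)a+r^2b+3r(1+r)^2c\\
+r^2(1+r)(1+6r+r^2)m_1+r^4(1+4r+r^2)m_2.
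\end{multline*}

\begin{lemma}\label{lem:third}
For every prime $p$, including $3$, and every splitting weight $f$, we have $(\Gamma_pf)(\Q_p^3)=\ell_p^{3/4}(f)$ at $w=\frac34$.
\end{lemma}

\begin{proof}
Here $u=r^3$ and $z=r$. The values of $(1-r)^2e_j'(111)$ for $j=0,1,2,3$ are $(1+r)^2$, $3+r$, $1+6r+r^2$ and $r(1+3r)$. For $p\ne3$ the lemma follows from \eqref{eq:alpha} and \eqref{eq:diag}. It remains to show that \eqref{eq:diag}, evaluated at $\Q_p^3$, holds for $p=3$ as well.

Write a form as $(a_0,3a_1,3a_2,a_3)$. Its discriminant is $-27D'$, where
\[
D'=a_0^2a_3^2-3a_1^2a_2^2+4a_0a_2^3+4a_1^3a_3-6a_0a_1a_2a_3.
\]
The value $(\cR_pf)(\Q_p^3)$ is twice the sum of $|D_A|_p^wf(A)/|\Aut A|$ over the algebras $A$ of discriminant class $-3$. The orbit map $g\mapsto gv$ has Jacobian $|\disc v|_p$. So for every $p$,
\begin{equation}\label{eq:igusa}
(\Gamma_pe_\Phi)(\Q_p^3)=\frac2{(1-p^{-1})(1-p^{-2})}\int_{D'\in\Q_p^{\times2}}\hat\Phi\,|D'|_p^{-w}\,da_0\cdots da_3,
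\end{equation}
the powers of $|3|_p$ having cancelled.

Let $\Lambda_i\subset\Z_p^4$ be the lattice on which the first $i$ coordinates are divisible by $p$. As in Lemma~\ref{lem:FT}, for $\Phi=\phi_j$ the integral is a combination of the integrals of $|D'|_p^{-w}$ over the parts of $\Lambda_i\setminus\Lambda_{i+1}$ where $D'$ is a square, for $0\le i\le3$. Let $p$ be odd. For $i=1$ and $i=2$, the derivatives $\partial D'/\partial a_3$ and $\partial D'/\partial a_0$ respectively are units, so $D'$ is uniformly distributed on $\Z_p$ and on $p\Z_p$ respectively. For $i=0$, a unipotent substitution makes $a_1=0$. Then $D'=a_0^2(a_3^2+4a_2^3/a_0)$, where $a_0$ is a uniformly distributed unit and $a_2,a_3$ are uniform on $\Z_p$. The case $i=3$ is the same with the coordinates reversed and with $p\Z_p$ in place of $\Z_p$.

It follows that \eqref{eq:igusa} is given by one rational function of $p$ and $p^{-w}$ for all odd $p$. This function equals $z^je_j'(111)$ for $p\ge5$, and hence also for $p=3$.

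The same description shows that the Legendre symbol $(D'/p)$ has sum zero over each $\Lambda_i/\Lambda_4$. Its Fourier transform on $V(\F_p)$ is thus orthogonal to $\phi_0,\dots,\phi_3,\delta_0$, and so is a multiple of $\chi$. Summing over $a_1=a_2=0$ shows that $\hat\chi=p^{-2}(D'/p)$ for all odd $p$. So the argument applies to $\Phi=\chi$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Subtract from $\cZ$ the algebras that are not fields, using Lemma~\ref{lem:GH}. Cyclic fields have weight $\frac13$ in $\cZ$. At $s=\frac12$ their series converges for $\Re w>\frac{11}{16}$, by Burgess's bound \cite{Bur}, so their weight is immaterial. By Theorem~\ref{thm:sieve}, the series $\sum L(\frac12,K)|D_K|^{-w}$ over fields of the given sign continues, with polynomial growth, to $\Re w\ge\frac34-\delta$ for some $\delta>0$. The form of $\cP$ shows that it has at most double poles at $1$, $\frac56$ and $\frac34$, and no others. Mellin inversion gives the asymptotic formula, with $A_\theta^\pm$ equal to the coefficient of $(w-\theta)^{-2}$. It remains to compute these coefficients.

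Let $\theta=1$ or $\frac56$. The polar lines through $(\frac12,\theta)$ are $w=\theta$ and $s+w=\theta+\frac12$. So $A_\theta^\pm$ is the residue at $s=\frac12$ of the residue along $w=\theta$. For large $\Re s$, the residue of $Z_q$ along $w=\theta$ is \eqref{eq:resfld} with $f_p=L_p(x)g_p$, plus \eqref{eq:resred} when $\theta=1$. By \eqref{eq:Lp} and \eqref{eq:Gsize}, these Euler products converge absolutely for $\Re s>\frac13$ once zeta factors are removed. The factors are $\zeta(2s)$ for $\ell^1_p$, $\zeta(2s)\zeta(s+\frac13)$ for $\ell_p^{5/6}$, and $\zeta(s)\zeta(2s)$ for \eqref{eq:resred}. By \eqref{eq:Gsize} the sum over $q$ with $\mu(q)$ converges absolutely, and it replaces each $g_p$ by $1$. The term \eqref{eq:resred} then becomes the residue of the series that we subtracted.

For $\theta=\frac34$ the polar line is $s_2=1$. On the right side of \eqref{eq:fe2}, only $K=\Q^3$ gives a double pole there. So for large $\Re s$, with $w=1-s/2$,
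\[
\lim_{s_2\to1}(s_2-1)^2Z_q=\tfrac16M_{\pm,+}(w)\prod_pg_p^*(\Q_p^3).
\]
For $p\nmid3q$, formula \eqref{eq:G} gives
\[
g_p^*(\Q_p^3)=G_p(p^{-1},x)(111)=\frac{1+O(|x|^3+|x|/p)}{(1-x)^3(1-px^3)}.
\]
The product is therefore $\zeta(s)^3\zeta(3s-1)$ times a product that converges absolutely for $\Re s>\frac13$. At $s=\frac12$, Lemma~\ref{lem:third} shows that the factor at $p$ is $(1-p^{-1})^2\ell_p^{3/4}(L_p(x)g_p)$. This is $O(p^{-3/2})$ for $p\mid q$, so we can again sum over $q$. Finally $s_2-1=2(w-\frac34)$ when $s=\frac12$, and the multiplication and reflection formulas for $\Gamma$ give
\[
M_{+,+}(\tfrac34)=\frac{\Gamma(1/4)^4}{2\pi},\qquad M_{-,+}(\tfrac34)=\sqrt2\,M_{+,+}(\tfrac34).
\]

Writing $L_p$ for $L_p(p^{-1/2})$, we obtain
\begin{equation}\label{eq:const}
\begin{aligned}
A_1^+&=\frac1{24}\prod_p(1-p^{-1})\,\ell_p^1(L_p),\\
A_{5/6}^+&=\frac{\zeta(1/3)\zeta(5/6)}{3\Gamma(2/3)^3}\prod_p(1-p^{-5/6})(1-p^{-1})\,\ell_p^{5/6}(L_p),\\
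A_{3/4}^+&=\frac{\Gamma(1/4)^4\zeta(1/2)^4}{48\pi}\prod_p(1-p^{-1/2})^4(1-p^{-1})^2\,\ell_p^{3/4}(L_p),
\end{aligned}
\end{equation}
together with the stated ratios $A_\theta^-/A_\theta^+$. The coordinates of $L_p$ are positive, and each $\ell_p^\theta$ is nonzero with nonnegative coefficients. So every factor in these absolutely convergent products is positive. Since $\zeta$ is negative on $(0,1)$, all the $A_\theta^\pm$ are positive.
\end{proof}

\end{document}
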